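\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Nb}{\bar N}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Capillary MOTS and Polyhedral Comparison]{Capillary Marginally Outer Trapped Surfaces and Polyhedral Comparison under the Dominant Energy Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in an initial data set with boundary, a trapped domain and an untrapped domain containing it are separated by a marginally outer trapped surface (MOTS) meeting the boundary at a prescribed angle. It is smooth and stable in dimensions three and four, and up to dimension seven in the free boundary case. We then prove Gromov's polyhedral comparison theorem under the dominant energy condition. This holds for every convex polytope in every dimension, with no spin assumption and with only an inequality for the dihedral angles. Data satisfying the comparison hypotheses carry a parallel null vector and are foliated by flat capillary MOTS. These results answer two questions of Alaee, Lesourd, and Yau.
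\end{abstract}

\maketitle

\section{Introduction}
Much of what is known about scalar curvature comes from minimal hypersurfaces. In general relativity these are replaced by \textit{marginally outer trapped surfaces} (MOTS), and nonnegative scalar curvature is replaced by the dominant energy condition. This paper develops that correspondence for manifolds with smooth or polyhedral boundary.

An \textit{initial data set} is a Riemannian manifold $(M^n,g)$ with a symmetric $2$-tensor $k$, both smooth up to the boundary. Its energy and momentum densities are
\begin{equation}\label{muJ}
\mu=\tfrac12\left(R_g+(\tr k)^2-|k|^2\right),\qquad J(v)=\sum_j(\nabla_{e_j}k)(v,e_j)-v(\tr k),
\end{equation}
and the \textit{dominant energy condition} is
\begin{equation}\label{DEC}
\mu\geq|J|.
\end{equation}
A hypersurface $\Sigma$ with unit normal $N$ and mean curvature $H=\dv_\Sigma N$ is a MOTS if $\theta_+=H+\tr_\Sigma k$ vanishes. It is \textit{capillary} with contact angle $\gamma$ if $\partial\Sigma\subset\partial M$ and $\ip{N,\Nb}=\cos\gamma$ along $\partial\Sigma$, where $\Nb$ is the outward unit normal of $\partial M$. The \textit{free boundary} case is $\gamma=\pi/2$.

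MOTS are not found by minimization. Closed ones were constructed by Andersson and Metzger \cite{AM} and by Eichmair \cite{E}, using the analysis of Jang's equation by Schoen and Yau \cite{SY}. Alaee, Lesourd, and Yau \cite{ALY} introduced stable capillary MOTS. They asked for an existence theorem, and for an extension of Gromov's polyhedral comparison theory \cite{G1} to the condition \eqref{DEC}. The later work that we know of on stable MOTS with boundary, such as Chai's curvature estimate \cite{Ch1}, takes the surface as given. We obtain the following results.

\medskip
\noindent\textbf{1. Existence of capillary and free boundary MOTS.} Let $\gamma:\partial M\to(0,\pi)$ be any smooth function. Theorem \ref{thmA} produces a capillary MOTS with contact angle $\gamma$ between a trapped and an untrapped barrier. No energy condition and no convexity of $\partial M$ are assumed. The singular set obeys the same bounds as for minimizing capillary hypersurfaces \cite{CEL}. When it is empty, the surface is stable in the sense of \cite{ALY}.

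\medskip
\noindent\textbf{2. Polyhedral comparison under the dominant energy condition.} Let $P\subset\R^n$ be a compact convex polytope with nonempty interior and outward unit normals $\n_i$. Fix a unit vector $e\in\R^n$ and define $\gamma_i\in[0,\pi]$ by $\cos\gamma_i=\ip{e,\n_i}$. A compact connected oriented manifold $M$ is \textit{of type $P$} if a neighborhood of $\partial M$ is identified, by a diffeomorphism, with a neighborhood of $\partial P$ in $P$. The topology of the interior is arbitrary. Denote the facets of $M$ by $F_i$, with outward unit normals $\Nb_i$ and mean curvatures $H_i$. Consider the conditions
\begin{align}
H_i+\cos\gamma_i\tr_{F_i}k&\geq\sin\gamma_i\,|k(\Nb_i,\cdot)^\top|&&\text{on each facet},\label{BDEC}\\
\ip{\Nb_i,\Nb_j}&\leq\ip{\n_i,\n_j}&&\text{on each face $F_i\cap F_j$ of codimension two}.\label{angle}
\end{align}
The first is the tilted boundary energy condition of \cite{ALM,Ch2}. The second says that the dihedral angles of $M$ are at most those of $P$. In Theorem \ref{thmB} we prove that if \eqref{DEC}, \eqref{BDEC} and \eqref{angle} hold, then all three are equalities everywhere.

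For $k=0$ this is Gromov's conjecture. Li \cite{Li} proved it for certain three-dimensional cones and prisms using capillary surfaces. Proofs using Dirac operators are due to Wang, Xie, and Yu \cite{WXY}, to Brendle \cite{Br} for matching angles, and to Bi \cite{Bi}. For general $k$, Tsang \cite{T} treated three-dimensional cubes, and B\"ar, Brendle, Chow, and Hanke \cite{BBCH} treated polytopes with matching angles. The closest result is that of Chai and Wan \cite{CW}. They use \eqref{BDEC}, but they take $M=P$, work with spinors, and assume the \textit{equality} $\ip{\Nb_i,\Nb_j}=\ip{\n_i,\n_j}$ wherever two facets meet. We remove the restrictions on both the angles and the topology.

\medskip
\noindent\textbf{3. Rigidity.} Theorem \ref{thmB} also describes the data satisfying these three conditions. There is a function $y$ without critical points such that
\[
\nabla^2y=-|\nabla y|\,k .
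\]
Its level sets are flat MOTS which meet $F_i$ at the angle $\gamma_i$. In any spacetime containing the data, $(|\nabla y|,\nabla y)$ are the lapse and shift of a null vector that is parallel along $M$.

\medskip
The comparison theorem does not use MOTS in a domain with edges, whose regularity would be a serious obstacle \cite{CW}. Instead we spread the boundary conditions over a thin layer, where they become a vector field $X$ and a map $\Phi$ to $\R^n$. We then solve a Jang equation once for each component of $\Phi$. All the resulting graphs are smooth, and the last one contradicts the cube inequality, which Bi and Zhu \cite{BZ} proved in all dimensions. Rigidity follows by duality.

Several ingredients have precedents. The map $\Phi$ is a vector-valued form of the potentials of $\mu$-bubbles \cite{G2} and of Callias operators \cite{CZ}. The exponential layer is modeled on Brendle's smoothing \cite{Br}, and a radial map is used near faces of codimension three in \cite{Bi}. Jang graphs are combined with all-dimensional Riemannian theorems in \cite{BW,HKLZ}, and successive enlargements of a metric that control a weighted scalar curvature appear in \cite{Ahat}. Non-spin comparison theorems for smooth domains are proved by dimension descent in \cite{KY,WWXZ}. Lapse and shift arise as multipliers in the work of Huang and Lee \cite{HL}.

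\section{Variations of the null expansion and the contact angle}
We allow two further pieces of data, a vector field $X$ and a function $h$. For a hypersurface $\Sigma$ let $A=\nabla N$, $\chi_+=A+k|_\Sigma$, $W=k(N,\cdot)^\top$, and
\[
\Theta=\theta_+-\ip{X,N}-h .
\]
We use \eqref{muJ} to define $\mu$ and $J$ also for a $2$-tensor $K$ that is not symmetric. Set
\begin{align*}
S(g,X)&=R_g+2\dv X-|X|^2,\\
\D(v)&=\mu+J(v)+\dv X-\tfrac12|X|^2-K(v,X)-h\tr K+\tfrac12h^2+dh(v).
\end{align*}
Let $\Pi=\nabla\Nb$ on $\partial M$. If $\Sigma$ has contact angle $\gamma$ and outward conormal $\nu$, then $\Nb=\cos\gamma\,N+\sin\gamma\,\nu$, and $\bar\nu=\sin\gamma\,N-\cos\gamma\,\nu$ is tangent to $\partial M$.

\begin{lemma}\label{var}
Suppose $\Theta=0$ on $\Sigma$, and consider a variation with normal speed $\varphi$.
\begin{enumerate}[(a)]
\item The variation of $\Theta$ is $L\varphi=-\Delta\varphi+\ip{2W+X^\top,\nabla\varphi}+(c-|A|^2)\varphi$, where $|c|$ is bounded in terms of the ambient data. If $\varphi>0$ and $Y=W-\nabla\log\varphi$, then, with $K=k$,
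\begin{equation}\label{SYid}
\frac{L\varphi}{\varphi}=\tfrac12S(g_\Sigma,X^\top+Y)-\tfrac12|Y|^2-\tfrac12|\chi_+|^2-\D(N).
\end{equation}
\item If $\Sigma$ has contact angle $\gamma$ and the variation is tangent to $\partial M$, then the variation of $\ip{N,\Nb}-\cos\gamma$ is $-\sin\gamma\,B\varphi$, where
\[
B\varphi=\partial_\nu\varphi-q\varphi,\qquad q=-\cot\gamma\,A(\nu,\nu)+\frac{\Pi(\bar\nu,\bar\nu)+\partial_{\bar\nu}\gamma}{\sin\gamma}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The form of $L$ follows from $\delta N=-\nabla\varphi$ and $\delta H=-\Delta\varphi-(|A|^2+\mathrm{Ric}(N,N))\varphi$. The standard variation formula \cite{AMS}, \cite[Lemma 2.1]{ALY} can be written as
\[
\varphi^{-1}\delta\theta_+=\dv_\Sigma Y-|Y|^2+\tfrac12R_\Sigma-\mu-J(N)-\tfrac12|\chi_+|^2+\theta_+\tr k-\tfrac12\theta_+^2 .
\]
Moreover
\[
\varphi^{-1}\delta\ip{X,N}=\dv X-\dv_\Sigma X^\top-H\ip{X,N}-\ip{X^\top,W-Y}.
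\]
Subtract this and $dh(N)$ from the first formula. Substituting $\theta_+=\ip{X,N}+h$ and $H=\theta_+-\tr k+k(N,N)$ gives \eqref{SYid}.

(b) Up to a vector tangent to $\partial\Sigma$, the variation field is $\varphi\bar\nu/\sin\gamma=\varphi N-\varphi\cot\gamma\,\nu$. Hence $\ip{\delta N,\Nb}=-\sin\gamma\,\partial_\nu\varphi-\cos\gamma\,A(\nu,\nu)\varphi$. Also $\ip{N,\delta\Nb}=\Pi(\bar\nu,\bar\nu)\varphi$ and $\delta\cos\gamma=-\varphi\,\partial_{\bar\nu}\gamma$.
\end{proof}

\section{Jang's Equation with a Capillary Boundary Condition}
In this section $M$ is compact with smooth, possibly empty, boundary, and $\beta=\cos\gamma$ takes values in $(-1,1)$. For $0<\tau\leq1$ and $w=\sqrt{1+|Du|^2}$, consider
\begin{equation}\label{jang}
\begin{aligned}
\mathcal Ju:=\dv\frac{Du}{w}+\tr k-\frac{k(Du,Du)}{w^2}-\frac{\ip{X,Du}}{w}-h&=\tau u&&\text{in }M,\\
\ip{Du,\Nb}&=\beta w&&\text{on }\partial M.
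\end{aligned}
\end{equation}
Extend the data trivially to $M\times\R$, and replace $h$ by $h+\tau t$. Then \eqref{jang} says that the graph $G$ of $u$, with normal $N=(Du,-1)/w$, has $\Theta=0$ and contact angle $\gamma$. Downward translation has normal speed $1/w$. It increases $\Theta$ at the rate $\tau$ and preserves the contact angle. Therefore
\begin{equation}\label{jacobi}
L(1/w)=\tau\quad\text{on }G,\qquad B(1/w)=0\quad\text{on }\partial G.
\end{equation}
By Theorem \ref{thmPDE}, \eqref{jang} has a smooth solution $u_\tau$, and $\tau|u_\tau|$ is bounded independently of $\tau$.

\begin{definition}
A \emph{domain} is a relatively open set $\Omega\subset M$ whose relative boundary is a smooth hypersurface transverse to $\partial M$. Let $N$ point out of $\Omega$. The domain is \emph{trapped} if $\Theta<0$ on this hypersurface and $\ip{N,\Nb}>\beta$ on its boundary. It is \emph{untrapped} if $\Theta>0$ and $\ip{N,\Nb}<\beta$.
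\end{definition}

\begin{lemma}\label{barrier}
Let $\Omega_-$ be trapped and $\Omega_+$ untrapped, with $\overline{\Omega}_-\subset\Omega_+$. One can change $h$ and $\beta$ away from $\overline\Omega_+\setminus\Omega_-$ so that the following holds for some $c>0$ and all small $\tau$: $u_\tau\leq-c/\tau$ on a fixed neighborhood of $\overline\Omega_-$, and $u_\tau\geq c/\tau$ on a fixed neighborhood of $M\setminus\Omega_+$.
\end{lemma}
\begin{proof}
Extend $M$ and the relative boundary of $\Omega_-$ slightly, and let $d$ be the signed distance to it, negative in $\Omega_-$. Choose $\delta,c>0$ so small that $\{|d|\leq3\delta\}$ lies in $\Omega_+$ and is foliated by smooth level sets with $\Theta<-3c$ and $\beta<\ip{Dd,\Nb}$, transverse to $\partial M$. Increase $h$ and decrease $\beta$ inside $\{d<-\delta\}$. Do this so that, on $\{d\leq-2\delta\}$, $h$ exceeds a large constant $h_0$ and $\beta$ is smaller than $-\max_{|d|\leq 3\delta}|\ip{Dd,\Nb}|$. Make the opposite changes outside $\overline\Omega_+$. Let $C$ bound $\tau|u_\tau|$ for the new data.

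Take a smooth function $\zeta$ with $\zeta'>0$, $\zeta(-3\delta)=-2c$, $\zeta(\delta)=-c$ and $\zeta(3\delta)\geq C+c$. Let $\chi$ be a cutoff that vanishes for $d\leq-3\delta$ and equals $1$ for $d\geq-2\delta$. Define $v=v(d)$ on $\{d\leq3\delta\}$ by $v=-2c/\tau$ for $d\leq-3\delta$, and
\[
\frac{v'}{\sqrt{1+v'^2}}=\chi\,\frac{\zeta'}{\sqrt{\tau^2+\zeta'^2}} .
\]
Then $-2c\leq\tau v\leq\zeta$ and $\tau v(3\delta)\geq C$. As $\tau\to0$, the right side of the display tends to $\chi$ in $C^1$. Thus $\mathcal Jv=\Theta+o(1)<-2c$ for $d\geq-2\delta$. For $d\leq-2\delta$ we have $\mathcal Jv\leq C'-h_0+o(1)$, with $C'$ independent of $h_0$ and $\zeta$, so we may take $h_0=C'+3c$. It follows that $\mathcal Jv<\tau v$. Similarly $\ip{Dv,\Nb}>\beta\sqrt{1+|Dv|^2}$ on $\partial M$.

So $u_\tau-v$ has no positive maximum, and $u_\tau\leq-c/\tau$ on $\{d\leq\delta\}$. For the other bound, change the signs of $u,k,h,\beta$.
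\end{proof}

The next lemma is a weighted form of the Schoen--Yau identity \cite{SY}.

\begin{lemma}\label{graph}
Let $K$ be a $2$-tensor with symmetric part $k$, let $u$ solve \eqref{jang}, and put $\hat g=g+du^2$. There are smooth vector fields $\hat X$ and $X'$, with $|X'|_{\hat g}\leq|X|+2|K|$, such that
\[
\tfrac12S(\hat g,\hat X)\geq\D(Du/w)+\tfrac12|\hat X-X'|_{\hat g}^2-\tau|u|\,(|h|+|\tr K|).
\]
\end{lemma}
\begin{proof}
Apply \eqref{SYid} on $G$ with $\varphi=1/w$. The left side is $\tau w$ by \eqref{jacobi}, and the derivative of $\tau t$ along $N$ is $-\tau/w$. Since $w\geq1/w$,
\[
\tfrac12S(\hat g,X^\top+Y)\geq\D_k(Du/w)+\tfrac12|Y|^2-\tau|u|\,(|h|+|\tr K|),
\]
where $\D_k$ is formed with $k$. Let $\omega=K-k$ and $V=\omega(N,\cdot)^\top$. As $\omega$ is antisymmetric, $\dv_GV=\sum_j(\nabla_{e_j}\omega)(N,e_j)$ and $|\omega|^2\geq2|V|^2$. Hence $\D_k+\dv_GV-\ip{X^\top,V}\geq\D+|V|^2$. The claim follows with $\hat X=X^\top+Y+V$ and $X'=X^\top+2V$, because $\hat X-X'=Y-V$.
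\end{proof}

\section{Existence of Stable Capillary Marginally Outer Trapped Surfaces}
Here $X=0$ and $h=0$, so that $\Theta=\theta_+$. A compact capillary MOTS is \emph{stable} if some $\varphi>0$ satisfies $L\varphi\geq0$ and $B\varphi=0$. For constant $\gamma$, this gives stability in the sense of \cite[Definition 5.1]{ALY}.

\begin{theorem}\label{thmA}
Let $(M^n,g,k)$, $n\geq3$, be a compact connected initial data set with smooth boundary, and let $\gamma:\partial M\to(0,\pi)$ be smooth. Let $\Omega_-\neq\emptyset$ be trapped and $\Omega_+\neq M$ untrapped, with $\overline\Omega_-\subset\Omega_+$. Then there is a relatively open set $\Omega$, with $\overline\Omega_-\subset\Omega$ and $\overline\Omega\subset\Omega_+$, whose interface $\Sigma=\overline{\partial\Omega\cap\operatorname{int}M}$ has the following properties.
\begin{enumerate}
\item Outside a closed singular set, $\Sigma$ is a smooth embedded capillary MOTS with contact angle $\gamma$, for the normal pointing out of $\Omega$.
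\item The singular set has Hausdorff dimension at most $n-8$ in the interior and at most $n-5$ on $\partial M$. If $\gamma\equiv\pi/2$, the latter bound improves to $n-8$. In particular, $\Sigma$ is smooth if $n\leq4$, or if $n\leq7$ and $\gamma\equiv\pi/2$.
\item If $\Sigma$ is smooth, then it is stable.
\end{enumerate}
\end{theorem}

We recall the regularity theory that is needed. Let $\mathcal F(\Omega)$ be the perimeter of $\Omega$ in the interior of a manifold with boundary, plus the integral of $\beta$ over the trace of $\Omega$ on the boundary. Call $\Omega$ a \emph{$C$-minimizer} if $\mathcal F(\Omega)\leq\mathcal F(\Omega')+C|\Omega\triangle\Omega'|$ for all compactly supported changes $\Omega'$. When $|\beta|<1$, the divergence theorem turns such sets into almost minimizers of an elliptic integrand. The following facts are in \cite{Ma} for the interior and in \cite{DM} for the boundary.
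\begin{enumerate}[(R1)]
\item A sequence of $C$-minimizers subconverges in $L^1_{\rm loc}$ to a $C$-minimizer, and the interfaces converge locally in Hausdorff distance. Blow-ups minimize perimeter in $\R^n$, or minimize $\mathcal F$ with constant $\beta$ in a half-space.
\item Outside a closed singular set, the interface is a $C^{1,\alpha}$ hypersurface with the prescribed contact angle. Near a regular point of a limit, the interfaces converge as $C^{1,\alpha}$ graphs.
\end{enumerate}
The blow-ups in (R1) satisfy the bounds in Theorem \ref{thmA}(2), by the classical interior theory and \cite[Theorem 1.1]{CEL}. Every $C$-minimizer then satisfies them too. Indeed, suppose its interior or boundary singular set has positive $\mathcal H^s$ measure. By (R2), the same holds for a blow-up at a point of positive upper $\mathcal H^s_\infty$ density.

\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Step 1. A cylindrical limit.} Change the data as in Lemma \ref{barrier}. The vector field $N=(Du_\tau,-1)/w$ on $M\times\R$ has unit length, and $\ip{N,\Nb}=\beta$ on the boundary. By \eqref{jang}, $|\dv N|\leq C$ uniformly in $\tau$. Integrating $\dv N$ over the difference of two sets shows that $\{u_\tau(x)<t\}$ is a $C$-minimizer. In the closed case this is Eichmair's observation \cite{E}.

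By the pigeonhole principle there is $t_\tau$ with $|t_\tau|\leq\tau^{-1/2}$ such that the set $\{|u_\tau-t_\tau|<\tau^{-1/4}\}$ has volume $O(\tau^{1/4})$. By (R1), the sets $\{u_\tau(x)<t+t_\tau\}$ therefore subconverge to a $C$-minimizer of the form $\Omega\times\R$. Comparison on long cylinders shows that $\Omega$ is a $C$-minimizer in $M$, which proves (2).

Since $\tau t_\tau\to0$, Lemma \ref{barrier} gives the inclusions. In particular, $\Sigma$ lies where the data were not changed. Near $\Sigma\times\R$ the translated graphs have contact angle $\gamma$ and $\theta_+=\tau(t+t_\tau)\to0$. By (R2) and the Schauder estimates for oblique problems, they converge smoothly near each regular point. This proves (1).

\emph{Step 2. Stability.} On a component of $\Sigma$, let $\lambda_1$ be the principal eigenvalue of $(L,B)$, with eigenfunction $\varphi_1>0$. These exist by the Krein--Rutman theorem. (Conjugation by a positive function reduces to $q\leq0$, as in \cite[Appendix A]{ALY}.) Suppose $\lambda_1<0$, and choose $T$ with $T^{-2}<-\lambda_1$. For small $\epsilon>0$, the function $\eta(t)=\cos(t/T)+\epsilon t^2$ is negative at $t=\pm\pi T$, and $-\eta''+\lambda_1\eta\leq-2\epsilon$ where $\eta\geq0$.

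The operators of $\Sigma\times\R$ are $L-\partial_t^2$ and $B$. Take a smooth $\varphi_2$ on $\Sigma$ with $B\varphi_2=-1$, and put $\psi=\varphi_1\eta+\epsilon'\varphi_2$ for $|t|\leq\pi T$. If $\epsilon'>0$ is small, then $\psi$ is positive somewhere and negative at $t=\pm\pi T$. Also $(L-\partial_t^2)\psi<0$ on $\{\psi\geq0\}$, and $B\psi<0$. These strict inequalities persist on the nearby part of the graph for small $\tau$.

Let $m>0$ be the maximum of $w\psi$ on that part. Then $\psi-m/w$ has maximum $0$. By \eqref{jacobi}, either $L\psi\geq m\tau$ or $B\psi\geq0$ at the maximum point, a contradiction. Hence $\lambda_1\geq0$.
\end{proof}

\section{A Degree Obstruction}
Let $K$ be a $2$-tensor, $X$ a vector field, $\Phi$ a map to $\R^n$, and $e\in\R^n$ a unit vector. For a linear isometry $E:\R^n\to T_xM$ define
\begin{equation}\label{defE}
\E=\mu+J(Ee)+\dv X-\tfrac12|X|^2-K(Ee,X)+\ip{\Phi,e}\tr K+\tfrac12|\Phi|^2-\tr(d\Phi\circ E).
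\end{equation}
Inequalities for $\E$ are meant for all $E$. Since $\E$ is affine in $E$, they extend to all linear maps of operator norm at most one. We use coordinates on $\R^n$ in which $e$ is the first basis vector.

We need Gromov's cube inequality \cite{G2}, but not its sharp constant. In all dimensions and without a spin assumption it is due to Bi and Zhu.

\begin{theorem}[\cite{BZ}]\label{cube}
Let $Q^d$ be a compact oriented Riemannian manifold with boundary and scalar curvature at least $\sigma>0$. Suppose a map $(Q,\partial Q)\to([-l,l]^d,\partial[-l,l]^d)$ has nonzero degree and $1$-Lipschitz components. Then $l\leq C(d)/\sqrt\sigma$.
\end{theorem}

\begin{proposition}\label{degree}
For $n\geq2$ there is a constant $C_n$ with the following property. Let $U$ be a relatively compact open set in an oriented Riemannian $n$-manifold, and let $K,X,\Phi$ be smooth near $\overline U$. Suppose that $|\Phi|_\infty<2\Lambda$ in $U$ and $|\Phi|_\infty=2\Lambda$ on $\partial U$, that $\E>0$ on $\overline U$, and that
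\begin{equation}\label{shell}
C_n|d\Phi|<\Lambda^2,\qquad\E>C_n|d\Phi|+(\tr K)^2\qquad\text{on }\overline U\cap\{|\Phi|_\infty\geq\Lambda\}.
\end{equation}
Then $\deg(\Phi,U,0)=0$.
\end{proposition}
\begin{proof}
\emph{Step 1. Making the potential blow up.} Embed a neighborhood of $\overline U$ in a closed oriented manifold and extend all the data. After decreasing $\Lambda$ slightly and shrinking $U$ accordingly, we may assume that $\pm2\Lambda$ are regular values of each component $\Phi_a$.

Fix a smooth odd nondecreasing function $\zeta$ on $(-2,2)$ which vanishes on $[-1,1]$, tends to $\infty$ at $2$, and satisfies $\zeta'\leq C_0(1+\zeta^2)$. Put $\zeta_a=\zeta(\Phi_a/\Lambda)$ and $\tilde\Phi_a=\Phi_a+\Lambda\zeta_a$. Replacing $\Phi$ by $\tilde\Phi$ changes $\E$ only where $|\Phi|_\infty\geq\Lambda$. There the change is at least
\[
\tfrac12\Lambda^2\sum_a\zeta_a^2-\Lambda|\zeta_1\tr K|-C_0|d\Phi|\sum_a(1+\zeta_a^2)\geq-(\tr K)^2-nC_0|d\Phi|,
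\]
if $C_n=4nC_0$. So $\E\geq\sigma>0$ on $U$ for $\tilde\Phi$. Choose an integer $m\geq1$ with $(|X|+2|K|)^2\leq m\sigma$ on $U$.

\emph{Step 2. Successive graphs.} Fix $l>0$. We construct smooth functions $u_a$, metrics $g_a=g_{a-1}+du_a^2$, and vector fields $X_a$ on the closed manifold, starting from $g_0=g$ and $X_0=X$. They will have two properties. First,
\begin{equation}\label{signs}
\pm u_a>l\quad\text{where }\pm\Phi_a\geq2\Lambda .
\end{equation}
Second, on $U_a=U\cap\{|u_1|,\dots,|u_a|\leq l\}$ and for all $g_a$-orthonormal vectors $E_{a+1},\dots,E_n$,
\begin{equation}\label{induct}
\tfrac12S(g_a,X_a)-\frac{|X_a|_{g_a}^2}{2(m+a)}+\sum_{b>a}\left(\tfrac12\tilde\Phi_b^2-d\tilde\Phi_b(E_b)\right)\geq\frac\sigma2-\frac{a\sigma}{4n}.
\end{equation}

At stage $a$ we use $g_{a-1}$ and $X_{a-1}$, with the tensor $K$ if $a=1$ and the zero tensor otherwise. The level sets of $\Phi_a$ near the levels $\pm2\Lambda$ have bounded curvature, while $\tilde\Phi_a$ blows up there. So, for $s<2\Lambda$ close to $2\Lambda$, the domains $\{\Phi_a<-s\}$ and $\{\Phi_a<s\}$ are respectively trapped and untrapped for any smooth $h$ equal to $-\tilde\Phi_a$ on $\{|\Phi_a|\leq s\}$. Lemma \ref{barrier} gives a solution $u_a$ of \eqref{jang}. For small $\tau$ it satisfies \eqref{signs}, and $|\Phi_a|<s$ wherever $|u_a|\leq l$.

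Let $X_a$ and $X'$ be given by Lemma \ref{graph}. The error term there is $O(\tau l)$ on $U_a$, and
\[
\frac{|X_a|^2}{m+a}\leq\frac{|X'|^2}{m+a-1}+|X_a-X'|^2 .
\]
Here $|X'|^2\leq m\sigma$ on $U$ if $a=1$, and $|X'|\leq|X_{a-1}|$ otherwise. The normal of the graph and the lifts of $E_{a+1},\dots,E_n$ are orthonormal for $g_{a-1}+dt^2$. Hence their projections $Du_a/w,E_{a+1},\dots,E_n$ are the columns of a map of $g_{a-1}$-operator norm at most one. By convexity, we may insert these vectors into $\E\geq\sigma$ if $a=1$, and into the previous case of \eqref{induct} otherwise. This proves \eqref{induct} for small $\tau$.

\emph{Step 3. The cube.} Let $u=(u_1,\dots,u_n)$ and $p=m+n$. By \eqref{signs}, $U_n$ is compact, and the linear homotopy from $u$ to $\Phi$ has no zero on $\partial U$. Each $u_a$ is $1$-Lipschitz for $g_n$. Integrating \eqref{induct} by parts gives
\[
\int\Big(\frac{4p}{p+1}|\nabla\psi|^2+R_{g_n}\psi^2\Big)\geq\frac\sigma2\int\psi^2
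\]
for all $\psi$ supported in the interior of $U_n$. Take first Dirichlet eigenfunctions on the components of a smooth domain in $U_n$ whose interior contains $U\cap\{|u|_\infty\leq l/2\}$, and rescale them. Near this set we get $\psi\geq1$ with $-\frac{4p}{p+1}\Delta\psi+R_{g_n}\psi\geq\frac\sigma2\psi$.

The metric $g_n+\psi^{4/(p+1)}|dz|^2$, $z\in\R^p$, has scalar curvature $R_{g_n}-\frac{4p}{p+1}\Delta\psi/\psi\geq\sigma/2$. Restrict $(u,z)$ to a smooth compact neighborhood of $\{|(u,z)|_\infty\leq l/2\}$, and truncate its components at $\pm l/2$. The resulting map has $1$-Lipschitz components and degree $\deg(\Phi,U,0)$. Since $p$ and $\sigma$ do not depend on $l$, Theorem \ref{cube} shows that this degree is zero.
\end{proof}

\section{Polyhedral Comparison}
The proof of rigidity applies the comparison theorem to links and to leaves. We therefore work in a class larger than the manifolds of type $P$.

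\begin{definition}
A \emph{labelled polyhedron} is a compact connected set $M=\bigcap_i\{\ell_i\leq0\}$ in an oriented $n$-manifold, given by finitely many smooth functions, together with unit vectors $\n_i\in\R^n$ such that the following hold.
\begin{enumerate}
\item Near each point of $M$ there are coordinates in which the $\ell_i$ vanishing at that point are linear, and define, without redundancy, a cone with nonempty interior.
\item There is a smooth $f:M\to\R^n$ with $\ip{f,\n_i}>0$ on $F_i=M\cap\{\ell_i=0\}$, such that $f:\partial M\to\R^n\setminus\{0\}$ has nonzero degree.
\end{enumerate}
\end{definition}

The \emph{faces} of $M$ are the components of intersections of facets. A manifold of type $P$ is a labelled polyhedron: put the origin inside $P$, and let $f$ extend the identification near the boundary.

Write $\beta_i=\ip{e,\n_i}$, and let $\Nb_i=\nabla\ell_i/|\nabla\ell_i|$ near $F_i$. The boundary counterpart of \eqref{defE} is
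\[
\B_i=\dv\Nb_i+\beta_i\tr K-K(Ee,\Nb_i)-\ip{X,\Nb_i}+\ip{\Phi,\n_i}.
\]
Inequalities for $\B_i$ are meant for all isometries with $E\n_i=\Nb_i$. For $K=k$, $X=0$ and $\Phi=0$, the inequalities $\E\geq0$ and $\B_i\geq0$ are exactly \eqref{DEC} and \eqref{BDEC}.

\begin{proposition}\label{strict}
Let $M$ be a labelled polyhedron of dimension $n\geq2$, with a metric satisfying \eqref{angle}. There are no smooth $K,X,\Phi$ with $\E>0$ on $M$ and $\B_i>0$ on every $F_i$.
\end{proposition}
\begin{proof}
Suppose there are, and extend them to a neighborhood of $M$. We modify $X$ and $\Phi$ until Proposition \ref{degree} applies. Adding $(X',\Phi')$ to $(X,\Phi)$ changes $\E$ by
\begin{equation}\label{incr}
\dv X'-\tr(d\Phi'\circ E)+\tfrac12|\Phi'|^2-\tfrac12|X'|^2-\ip{X,X'}+\ip{\Phi,\Phi'}-K(Ee,X')+\ip{\Phi',e}\tr K.
\end{equation}
Let $\n=f/|f|$ near $\partial M$, and choose $c_0>0$ with $\ip{\n,\n_i}>c_0$ on each $F_i$. Fix a vector field $V$ with $\ip{V,\Nb_i}\leq-1$ on each $F_i$.

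\emph{Step 1. Removing the faces of codimension at least three.} Let $\kappa>0$. We claim that we can remove thin closed tubes around these faces, modify $X$, and add a term $\psi\n$ to $\Phi$, as follows. The new $X$ is continuous up to the tubes. The function $\psi\geq0$ is supported near $\partial M$ and tends to $\infty$ at the tubes. Off the tubes, in a neighborhood of $M$,
\begin{equation}\label{excise}
\E\geq\sigma+c_1\psi^2,\qquad|d\Phi|\leq\kappa\psi^2+C,\qquad\B_i\geq\sigma\ \text{ on }F_i .
\end{equation}
Here $\sigma,c_1>0$, and $c_1$ does not depend on $\kappa$.

We treat the faces one at a time, each after its proper faces. Let $S$ have codimension $m\geq3$, and let $r$ be the distance to a submanifold extending $S$. Put $V_S=\sum_{F_i\supset S}\nabla\ell_i$. For $F_i\supset S$ we have $\ip{\nabla r,\nabla\ell_i}=\ell_i/r+O(r)$. Thus, in $M$ near $S$,
\[
\ip{V_S,\nabla r}<-c_2<0,\qquad\ip{\nabla r,\Nb_i}=O(r)\ \text{ on }F_i\supset S .
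\]
Also $\Delta r=(m-1)/r+O(1)$. If $\delta$ is small, then outside the earlier tubes the set $\{r\leq\delta\}$ meets only facets that contain $S$.

Fix smooth nondecreasing functions $a,b$ on $(0,3)$. We require $a(t)=t$ near $0$, $a=1$ for $t\geq1$, $b=0$ for $t\leq1$, and $b=1/(3-t)$ near $3$. Let $\bar b=b/(1+b)$. Then
\[
t|a'|+t|\bar b'|\leq Ca,\qquad b+t|b'|\leq C(a+b^2).
\]
Evaluate these functions at $t=\epsilon r^{-\alpha}$, remove the tube $\{t\geq3\}$, and set
\[
X'=\frac ar\nabla r+\frac{c\,\bar b}{r}V_S+C_1aV,\qquad\Phi'=\psi_S\n,\qquad\psi_S=\frac br .
\]
On $F_i\supset S$, the change in $\B_i$ is at least $(C_1-C)a+(c_0-c|V_S|)b/r$. This is nonnegative if $C_1$ is large and $c$ is small.

The previous $X$ is bounded, and $\ip{\Phi,\Phi'}\geq-C'b/r$ because the previous $\psi$ is nonnegative. Hence $r^2$ times \eqref{incr} is at least
\begin{equation}\label{hardy}
(m-2)a-\tfrac12a^2+\tfrac12b^2-b+cc_2\bar b-\tfrac12c^2|V_S|^2\bar b^2-(C\alpha+C'r)(a+b^2).
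\end{equation}
Only $C'$ depends on the earlier steps. We have dropped the term $-ca\bar b\ip{V_S,\nabla r}\geq0$. The bound on $\ip{V_S,\nabla r}$ is used only where $1\leq t<3$, and there it persists in a neighborhood of $M$.

Choose $c$ so that also $c|V_S|^2\leq c_2$. Where $b=0$, the first six terms of \eqref{hardy} sum to at least $a/2$. Elsewhere $a=1$, and they sum to at least $\frac12(b-1)^2+\frac12cc_2\bar b$. In both cases the sum is at least $2c_3(a+b^2)$, with $c_3>0$ depending only on $cc_2$. So for small $\alpha$ and $\delta$, the quantity $\E$ increases by at least $c_3\psi_S^2$ on $\{r\leq\delta\}$. Moreover $|d\Phi'|\leq C\alpha\psi_S^2+C''$, where $C''$ may depend on $\epsilon$ and $\alpha$.

Finally, cut off $X'$ between $r=\delta/2$ and $r=\delta$. There $\Phi'=0$ and the changes are $O(\epsilon)$, so for small $\epsilon$ they cost at most half of the current $\sigma$. After finitely many steps we obtain \eqref{excise} with $\psi=\sum_S\psi_S$, provided that $\alpha$ is small in terms of $\kappa$.

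\emph{Step 2. Making the angle inequality strict.} Outside the open tubes, each point of $M$ lies in at most two facets. Choose $s_0>0$ so that no such point has $|\ell_j|\leq s_0$ for three indices $j$. Let $\zeta$ be supported in $(-s_0,s_0)$, with $\zeta(s)=s$ near $0$. For small $\delta>0$, replace each $\ell_i$ by $\ell_i-\delta\sum_{j\neq i}\zeta(\ell_j)$.

This preserves the remaining part of each face $F_i\cap F_j$. Along it, the new normals point along $\nabla\ell_i-\delta\nabla\ell_j$ and $\nabla\ell_j-\delta\nabla\ell_i$, so the angle between them is strictly larger. Up to the tubes, $\B_i$ is the sum of a continuous function and $\psi\ip{\n,\n_i}\geq0$, so its positivity is an open condition.

Decrease $\sigma$, take $\delta_1>0$ small, and let $M'$ be the set $\bigcap_i\{\ell_i\leq\delta_1\}$ with the tubes removed. Call the index $i$ \emph{near} at a point of $M'$ if $\ell_i\geq-\delta_1$ there. By compactness, the first two inequalities in \eqref{excise} hold on $M'$, and for near indices
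\begin{equation}\label{near}
\B_i\geq\sigma,\qquad\ip{\n,\n_i}\geq c_0,\qquad\ip{\Nb_i,\Nb_j}\leq\ip{\n_i,\n_j}.
\end{equation}
Extend $\Nb_i$ smoothly to the points where $i$ is not near.

\emph{Step 3. The boundary layer.} Let $\lambda$ be large, and put $s_i=e^{\lambda\ell_i}$, $\eta=\epsilon_0/\lambda$ and $\Lambda=\lambda^4$, where $\epsilon_0>0$ is small and fixed. Add
\[
X'=(1-\eta)\sum_is_i\Nb_i,\qquad\Phi'=\sum_is_i\n_i .
\]
Taking the inner product with $\n$ shows that $\psi+c_0\sum_is_i\leq|\Phi+\Phi'|+C$. Hence $U=\{x\in M':|\Phi+\Phi'|_\infty<2\Lambda\}$ has compact closure in the interior of $M'$. It contains all zeros of $f$, and $\ip{\Phi+\Phi',f}>0$ on $\partial U$. Thus $\deg(\Phi+\Phi',U,0)\neq0$.

On $\overline U$ we have $\psi+\sum_is_i\leq C\lambda^4$. Therefore the indices that are not near contribute $O(\lambda^4e^{-\lambda\delta_1})$ to \eqref{incr}. For a near index, the terms linear in $s_i$ are
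\[
s_i\left(\tfrac12\lambda|\nabla\ell_i|\,|E\n_i-\Nb_i|^2+\B_i(E)+O(\epsilon_0)\right).
\]
Composing $E$ with a rotation that takes $E\n_i$ to $\Nb_i$ gives $\B_i(E)\geq\sigma-C|E\n_i-\Nb_i|$. So the bracket is at least $\sigma-C/\lambda-C\epsilon_0$, which is positive for a suitable $\epsilon_0$ and large $\lambda$. By \eqref{near}, the quadratic terms satisfy $\frac12|\Phi'|^2-\frac12|X'|^2\geq\frac\eta2|\Phi'|^2-o(1)$.

The new data therefore satisfy
\[
\E\geq\frac\sigma2+c_1\psi^2+\frac{\epsilon_0}{2\lambda}|\Phi'|^2,\qquad|d(\Phi+\Phi')|\leq\kappa\psi^2+C\lambda^5\qquad\text{on }\overline U .
\]
Also $\psi\leq3\sqrt n\,\Lambda$ on $\overline U$. Where $|\Phi+\Phi'|_\infty\geq\Lambda$, one of $\psi$ and $|\Phi'|$ is at least $\Lambda/3$, so $\E\geq\frac12c_1\psi^2+c\lambda^7$ with $c>0$. Thus \eqref{shell} holds if $\kappa$ is small in terms of $n$ and $c_1$, and $\lambda$ is large. This contradicts Proposition \ref{degree}.
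\end{proof}

We now pass from strict to weak inequalities. This is where non-symmetric tensors are used.

\begin{proposition}\label{weak}
Let $M$ be a labelled polyhedron of dimension $n\geq2$, and let $(g,k)$ satisfy \eqref{DEC}, \eqref{BDEC} and \eqref{angle}. Then the following hold.
\begin{enumerate}[(a)]
\item There are a smooth function $\rho>0$ and a smooth vector field $Z$, with $|Z|\leq\rho$, such that
\begin{gather}
d\rho=-k(Z,\cdot),\qquad\nabla Z=-\rho k,\qquad\rho\mu+J(Z)=0\qquad\text{on }M,\label{par}\\
\ip{Z,\Nb_i}=\rho\beta_i,\qquad\rho(H_i+\beta_i\tr k)=k(Z,\Nb_i)\qquad\text{on }F_i.\label{parb}
\end{gather}
\item If $|Z|=\rho$ and $\xi=Z/\rho$, then for every unit vector $v\perp e$ and every smooth function $\psi$,
\begin{equation}\label{flux}
\sum_i\ip{v,\n_i}\int_{F_i}\rho\psi\leq\int_M\rho\,\big|\nabla\psi-\ip{\nabla\psi,\xi}\xi\big| .
\end{equation}
\item Equality holds everywhere in \eqref{DEC}, \eqref{BDEC} and \eqref{angle}.
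\item If $k=0$, then $g$ is flat.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Consider $(K,X,\Phi)=(k+tT,tV,t\Psi)$, where $T$ is any $2$-tensor, $V$ is any vector field, and $\Psi$ takes values in $e^\perp$. The derivatives at $t=0$ are
\begin{align*}
\dot\E&=\tr k\tr T-\ip{k,T}+\sum_j(\nabla_{e_j}T)(Ee,e_j)-d(\tr T)(Ee)\\
&\qquad+\dv V-k(Ee,V)-\tr(d\Psi\circ E),\\
\dot\B_i&=\beta_i\tr T-T(Ee,\Nb_i)-\ip{V,\Nb_i}+\ip{\Psi,\n_i}.
\end{align*}
Let $\mathcal Z$ be the disjoint union of the compact sets of pairs $(x,E)$ on which $\E$, respectively $\B_i$, vanishes at $t=0$. For $\B_i$ we require $x\in F_i$ and $E\n_i=\Nb_i$. If $(\dot\E,\dot\B_i)$ were positive on $\mathcal Z$, then the data for small $t>0$ would contradict Proposition \ref{strict}. By the Hahn--Banach theorem, some probability measure on $\mathcal Z$ annihilates all of these derivatives.

Push its $\E$-part forward to $M$, with the weights $1$ and $Ee$. This gives measures $\rho$ and $Z$ with $|Z|\leq\rho$. The $\B_i$-parts likewise give measures $\rho_i$ and $Z_i$ on $F_i$. Testing with $V$ and $T$ supported in the interior, we find
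\[
d\rho=-k(Z,\cdot),\qquad\nabla Z=(\dv Z+\rho\tr k)g-\rho k
\]
in the sense of distributions. The trace of the second equation gives $\dv Z+\rho\tr k=0$. So $(\rho,Z)$ is a parallel section of $\R\oplus TM$ for a smooth connection. It is therefore smooth in the interior. Parallel transport along segments in convex charts extends it smoothly to $M$.

Next test with $V=\sum_i\epsilon\zeta(\ell_i/\epsilon)\nabla\ell_i$, where $\zeta$ has compact support and $\zeta(s)=s$ near $0$. As $\epsilon\to0$, $V$ tends to $0$ uniformly, and $\dv V$ tends boundedly to $\sum_i|\nabla\ell_i|^2\mathbf 1_{F_i}$. Hence the measure $\rho$ gives no mass to $\partial M$.

Integration by parts for general $V$ now yields $\sum_i\Nb_i(\rho_i-\rho\,dA_{F_i})=0$. The normals at any point lie in an open half-space, so $\rho_i=\rho\,dA_{F_i}$ for each $i$. In particular the parallel section is not zero, and so $\rho>0$ everywhere. For general $T$ we get
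\[
\sum_i\int_{F_i}T(Z\,dA-dZ_i,\Nb_i)+(\rho\beta_i-\ip{Z,\Nb_i})\tr T\,dA=0 .
\]
Taking $T$ to be a multiple of $g-\Nb_i\otimes\Nb_i$, supported away from the other facets, gives $\ip{Z,\Nb_i}=\rho\beta_i$. It follows that $Z_i=Z\,dA_{F_i}$. The two remaining identities hold because the measure is supported in $\mathcal Z$.

(b) An average of unit vectors has unit length only if they coincide. Thus $Ee=\xi$, and so $Ev\perp\xi$, almost everywhere for the $\E$-part of the measure. Testing with $\Psi=\psi v$ gives \eqref{flux}.

(c) The measures $\rho$ and $\rho_i$ have full support. This gives equality in \eqref{DEC} and \eqref{BDEC}.

Suppose \eqref{angle} is strict at a point lying in exactly two facets $F_i$ and $F_j$. Take coordinates $(\ell_i,\ell_j,z)$ centered there. Let $s=\epsilon+\ell_j-|z|^2$, and let $\zeta(s)=e^{-1/s}$ for $s>0$ and $\zeta(s)=0$ otherwise. Near that point, replace $F_i$ by $\{\ell_i=-t\zeta(s)\}$. For small $\epsilon$, and then small $t>0$, we obtain a labelled polyhedron that still satisfies \eqref{angle}. The difference of the two sides of \eqref{BDEC} increases by at least $t(c\zeta''-C\zeta'-C\zeta)$, with $c>0$. This is positive where $0<s\leq\epsilon$, if $\epsilon$ is small. That contradicts the equality in \eqref{BDEC} for the new polyhedron.

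(d) If $k=0$, the hypotheses do not involve $e$. Applying (a) to the standard basis vectors gives parallel fields $Z_1,\dots,Z_n$ such that $\ip{Z_a,\Nb_i}$ is the $a$th component of $\n_i$. Suppose $\sum_av_aZ_a=0$ with $v\neq0$. Then $v\perp\n_i$ for all $i$, so $f|_{\partial M}$ omits the line $\R v$ and has degree zero. This is impossible. So the $Z_a$ form a parallel frame.
\end{proof}

\section{Rigidity of Polyhedral Initial Data Sets}

\begin{theorem}\label{thmB}
Let $P\subset\R^n$, $n\geq3$, be a compact convex polytope with nonempty interior, and let $e$ be a unit vector. Let $(M,g,k)$ be an initial data set of type $P$ satisfying \eqref{DEC}, \eqref{BDEC} and \eqref{angle}. Then the following hold.
\begin{enumerate}
\item Equality holds everywhere in \eqref{DEC}, \eqref{BDEC} and \eqref{angle}.
\item There is a smooth function $y$ on $M$ with $\nabla y\neq0$ and $\nabla^2y=-|\nabla y|k$.
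\item The two extreme level sets of $y$ are faces of $M$. Every other level set is a connected flat MOTS with normal $\xi=\nabla y/|\nabla y|$. It has $\chi_+=0$ and $\mu+J(\xi)=0$, and it meets $F_i$ at the angle $\gamma_i$.
\item If $k=0$, then $g$ is flat.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{weak} gives (1) and (4), as well as $\rho$ and $Z$. Put $\xi=Z/\rho$. Let $S^+$ and $S^-$ be the faces of $M$ corresponding to the faces of $P$ on which $\ip{e,\cdot}$ is largest and smallest. For a face $S$, write $I(S)=\{i:F_i\supset S\}$. Then $\pm e$ is a nonnegative combination of the $\n_i$, $i\in I(S)$, exactly when $S\subset S^\pm$.

\emph{Step 1. The vector $(\rho,Z)$ is null.} Let $x$ lie in the relative interior of $S^+$, and let $m$ be the codimension of $S^+$. Write $e=\sum_{I(S^+)}a_i\n_i$ with all $a_i>0$. Let $\xi'$ be the projection of $\xi$ to the normal space of $S^+$ at $x$, so that $\ip{\xi',\Nb_i}=\beta_i$ for $i\in I(S^+)$. We claim that $|\xi'|=1$.

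If $m\leq2$, these $\Nb_i$ and $\n_i$ have the same Gram matrix by (1). Then $1=\sum a_i\beta_i=\ip{\xi',\sum a_i\Nb_i}\leq|\xi'|\leq1$.

Suppose $m\geq3$ and $|\xi'|<1$. Regard the $\Nb_i$ as linear forms defining the tangent cone of $M$ modulo $T_xS^+$. Give this quotient the Euclidean structure whose dual inner product is $\ip{\cdot,\cdot}-\ip{\xi',\cdot}\ip{\xi',\cdot}$. If $i=j$, or if $F_i$ and $F_j$ meet in codimension two, the new product of $\Nb_i$ and $\Nb_j$ is
\[
\ip{\n_i,\n_j}-\beta_i\beta_j=\ip{\n_i-\beta_ie,\n_j-\beta_je}.
\]
The section of the corresponding cone of $P$ by $\{\ip{e,\cdot}=-1\}$ is a compact polytope $P'$ of dimension $m-1\geq2$, with normals $\n_i-\beta_ie$. Hence the spherical link of our cone is of type $P'$ and has the same dihedral angles as $P'$. It has totally geodesic facets and positive scalar curvature. This contradicts Proposition \ref{weak}(c) with $k=0$, and proves the claim.

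By \eqref{par}, $\rho^2-|Z|^2$ is constant, so $|\xi|=1$ on $M$. The same argument applies to $S^-$. By continuity, along $S^\pm$ the vector $\xi$ lies in the span of the $\Nb_i$, $i\in I(S^\pm)$.

\emph{Step 2. The leaves.} Since $k$ is symmetric, $Z=\nabla y$ locally. On a level set $\Sigma$ of $y$, \eqref{par} gives $A=-k|_\Sigma$, so $\chi_+=0$. By \eqref{parb}, $\Sigma$ meets $F_i$ at the angle $\gamma_i$. The level sets move with speed $\varphi=1/\rho$, so $L\varphi=0$, and $B\varphi=0$ where $0<\gamma_i<\pi$. Also $\nabla^\Sigma\log\varphi=W$. Now \eqref{SYid} and \eqref{par} give $R_\Sigma=2(\mu+J(\xi))=0$.

Let $\kappa_i$ be the mean curvature of $\Sigma\cap F_i$ in $\Sigma$, where $0<\gamma_i<\pi$. From $\Nb_i=\beta_i\xi+\sin\gamma_i\,\nu$ we get
\[
H_i=\Pi(\bar\nu,\bar\nu)+\beta_i\big(H-A(\nu,\nu)\big)+\kappa_i\sin\gamma_i .
\]
The equation $B\varphi=0$ reads $\Pi(\bar\nu,\bar\nu)-\beta_iA(\nu,\nu)=\sin\gamma_i\,k(\xi,\nu)$. Together with $H=-\tr_\Sigma k$ and \eqref{parb}, this gives $\kappa_i=0$. By (1), along faces of codimension two the conormals of $\Sigma$ have the same inner products as the vectors
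\[
\n_i'=(\n_i-\beta_ie)/\sin\gamma_i\in e^\perp .
\]

\emph{Step 3. The extreme points of $y$.} Let $T^\pm$ be the set of $x\in\partial M$ at which $\pm\xi$ is a nonnegative combination of the normals of the facets through $x$. We claim that $\{T^+,T^-\}=\{S^+,S^-\}$.

Let $x\in T^+$. There is a face $S\ni x$, of codimension $m$ say, such that $dy(x)=\sum_{I(S)}b_i\,d\ell_i(x)$ with all $b_i>0$. Suppose $S$ lies in neither $S^+$ nor $S^-$. Then some unit vector $v\perp e$ has $\ip{v,\n_i}>0$ for all $i\in I(S)$.

Normalize $y(x)=0$. For small $\delta$, choose a ball of radius $2\delta$, centered on $S$ at distance $O(\delta)$ from $x$, that meets only facets with $i\in I(S)$. In this ball $y=\sum b_i\ell_i+O(\delta^2)$. Let $\epsilon=\delta^{3/2}$ and $\psi=\eta\,\chi(y/\epsilon)$. Here $\eta$ is a cutoff for the ball with $|\nabla\eta|\leq C/\delta$, and $\chi\geq0$ equals $1$ on $[-1,\infty)$ and $0$ on $(-\infty,-2]$. The function $\psi$ is supported within distance $O(\epsilon)$ of $S$, and only $\nabla\eta$ contributes to the right side of \eqref{flux}. That inequality gives
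\[
c\,\epsilon^{m-1}\delta^{n-m}\leq C\epsilon^m\delta^{n-m-1}
\]
with $c>0$, which is false for small $\delta$.

So $S\subset S^\pm$ for one of the signs. By Step 1, $\xi$ is normal to that face, which forces $S=S^\pm$. Thus at each point of $T^+$, the vector $\xi$ lies in the relative interior of the normal cone of $S^+$ or of $S^-$. It follows that $T^+$ is open and closed in $S^+\cup S^-$. The same holds for $T^-$, and $T^+\cap T^-=\emptyset$.

It remains to see that both sets are nonempty. Since $\partial M$ is simply connected, $y$ is single valued on it. Let $x$ be a maximum point of $y|_{\partial M}$. If $x$ is interior to a facet $F_i$, then $\beta_i=\pm1$ and $y$ is constant on $F_i$. So we may assume that $x$ lies in at least two facets. The tangent cone of $M$ at $x$ is then the convex hull of its boundary, and hence $x\in T^+$. A minimum point gives a point of $T^-$ in the same way. This proves the claim.

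\emph{Step 4. The function $y$ is global.} Normalize $y=0$ on the face $T^+$. Since the $b_i$ are positive along $T^+$, we have $y\leq-c\operatorname{dist}(\cdot,T^+)$ near it, with $c>0$. By Farkas' lemma and a partition of unity, there is a vector field $Y_+$ on $M\setminus T^+$ that points strictly inward along $\partial M$ and has $\ip{Z,Y_+}=1$.

Let $t(x)\in(0,\infty]$ be the lifetime of the forward trajectory of $Y_+$ from $x$. It is finite exactly when the trajectory approaches $T^+$, and $t=-y$ near $T^+$. The set $\{t<\infty\}$ is open. On it $\nabla t=-Z$, since the flow preserves the closed form dual to $Z$. So $t$ stays bounded along any compact path for as long as it is finite. As $t$ is lower semicontinuous, it is finite everywhere.

Thus $y=-t$ is a global potential for $Z$, and its maximum set is $T^+$. This proves (2). In the same way, using an inward field $Y_-$ with $\ip{Z,Y_-}=-1$, the minimum set of $y$ is $T^-$. The flows of $Y_+$ and $Y_-$ retract the connected set $M\setminus(T^+\cup T^-)$ onto any intermediate level set $\Sigma_s=\{y=s\}$. So $\Sigma_s$ is connected.

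\emph{Step 5. The leaves are flat.} By Sard's theorem, almost every $\Sigma_s$ is transverse to all faces, and is therefore locally a convex cone. We check that it is a labelled polyhedron with the labels $\n_i'$. Since $\Sigma_s$ avoids $S^\pm$, a partition of unity gives $f':\Sigma_s\to e^\perp$ with $\ip{f',\n_i'}>0$ on $\Sigma_s\cap F_i$.

Let $\Psi=\sum_i\chi_i\n_i$, where $\chi_i\geq0$ is positive on $F_i$ and supported very close to it. Let $\Psi'$ be the projection of $\Psi$ to $e^\perp$. Then $\ip{\Psi,f}>0$ on $\partial M$, and $\ip{\Psi',f'}>0$ on $\partial\Sigma_s$. On $\partial M$, the map $\Psi'$ vanishes only near $S^\pm$, and at such zeros $\Psi$ is a positive multiple of $\pm e$. By Steps 3 and 4, $y-s$ has opposite signs on $S^+$ and $S^-$. So, for one choice of sign, the linear homotopy from $\Psi$ to $\Psi'\pm(y-s)e$ has no zero on $\partial M$. The degree of the latter map is, up to sign, the degree of $\Psi'$ on $\partial\Sigma_s$. Hence $f'$ has nonzero degree.

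By Step 2, Proposition \ref{weak}(d) applies to $\Sigma_s$ in dimension $n-1$. Thus almost every leaf is flat, and by continuity all of them are. This proves (3).
\end{proof}

\appendix
\section{Quasilinear Elliptic PDE with Capillary Boundary Condition}
The gradient estimate below adapts the maximum principle method for capillary graphs \cite{Ko} to an equation that depends on the normal.

\begin{theorem}\label{thmPDE}
Let $M$ be compact with smooth, possibly empty, boundary. Let $g,k,X,h,\beta$ be smooth, with $|\beta|<1$. For $0<\tau\leq1$, the problem \eqref{jang} has a smooth solution, and $\tau|u|+\tau|Du|\leq C$ with $C$ independent of $\tau$.
\end{theorem}
\begin{proof}
We first estimate a given solution. Let $d$ be smooth, with $d=0$ and $Dd=\Nb$ on $\partial M$. Choose $a>0$ with $a/\sqrt{1+a^2}>\max|\beta|$. By the boundary condition, $u-ad$ has no maximum on $\partial M$. At an interior maximum, $\tau u=\mathcal Ju\leq\mathcal J(ad)\leq C$. The lower bound is symmetric, so $\tau|u|\leq C$. The equation then gives $|H|\leq C$ and $|\nabla H|\leq C(1+|A|)$ on the graph $G$.

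Let $V$ be a vector field on $M$ with $|V|<1$ and $V=\beta\Nb$ on $\partial M$. Put $\psi_0=1-\ip{V,N}$ on $G$. The Codazzi equation gives
\[
\Delta\ip{V,N}=\ip{V,\nabla H}-|A|^2\ip{V,N}+O(1+|A|).
\]
By Lemma \ref{var}(a), $L\psi_0\leq-|A|^2+C(1+|A|)$. Also $|\nabla\psi_0|\leq C(1+|A|)$. On $\partial G$ we have $\psi_0=\sin^2\gamma$, and both $\partial_\nu\psi_0$ and $q\psi_0$ equal $-\cos\gamma\sin\gamma\,A(\nu,\nu)+O(1)$. Thus $|B\psi_0|\leq C$.

Since $\partial_\nu d=\sin\gamma$, we can fix $b$ so large that $\psi=e^{-bd}\psi_0$ satisfies $B\psi<0$. The function $e^{-bd}$ has bounded gradient and bounded Laplacian on $G$. Hence $L\psi\leq C$, and $C^{-1}\leq\psi\leq C$.

Let $m>0$ be the minimum of $1/(w\psi)$. Then $1/w-m\psi$ has minimum $0$. By \eqref{jacobi}, $B(1/w-m\psi)>0$, so the minimum is not attained on $\partial G$. At an interior minimum point, $\tau=L(1/w)\leq mL\psi\leq Cm$. Therefore $w\leq C/\tau$.

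These bounds remain uniform when $k,X,h,\beta$ are multiplied by $s\in[0,1]$. For fixed $\tau$, they make \eqref{jang} a uniformly elliptic conormal problem. The $C^{1,\alpha}$ estimates of \cite[Chapter 10]{LU} and Schauder theory then bound all derivatives. The linearization has zeroth order coefficient $-\tau$ and an oblique boundary condition without zeroth order term, so it is invertible. For $s=0$ we have the solution $u=0$, and the continuity method gives a solution for $s=1$.
\end{proof}

\end{document}
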